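\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\e{{\mathrm e}}\def\dif{{\mathrm d}}\def\eps{\varepsilon}
\def\<{\langle}\def\>{\rangle}
\def\mR{{\mathbb R}}\def\mE{{\mathbb E}}\def\mP{{\mathbb P}}\def\mQ{{\mathbb Q}}
\def\mX{{\mathbb X}}\def\mY{{\mathbb Y}}\def\mH{{\mathbb H}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cF{{\mathcal F}}\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}\def\cW{{\mathcal W}}
\def\sD{{\mathscr D}}\def\sE{{\mathscr E}}\def\sL{{\mathscr L}}\def\sP{{\mathscr P}}
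\def\sT{{\mathscr T}}\def\sV{{\mathscr V}}
\def\geq{\geqslant}\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[Convergence beyond the phase transition]{Convergence to equilibrium beyond the phase transition for McKean--Vlasov systems with singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the law of a confined McKean--Vlasov diffusion on $\mR^d$ with a symmetric pair interaction converges to a single invariant measure, at every temperature and for every interaction strength. The convergence holds in relative entropy, at a rate that is at least polynomial. Nothing is assumed about the invariant measures, which may be degenerate or form continua, and the potentials need not be convex, analytic or even $C^1$. Forces with $L^p$ singularities, $p>d$, or with polynomial growth are allowed. Coulomb and other locally integrable forces are allowed for solutions with bounded density. We prove the same result for the kinetic Vlasov--Fokker--Planck dynamics with measurable forces and polynomial confinement. The proofs rest on a \L ojasiewicz inequality between the free energy and the entropy relative to the frozen equilibrium, and on hypercontractivity of kinetic Langevin semigroups with rough potentials. We also describe the phase portrait. For a generic confinement all solutions converge exponentially. For the overdamped equation with Lipschitz or quadratic interaction, almost every initial law avoids the unstable equilibria, and generically the basins of the stable ones are open with dense union. Finally, phase transitions occur only at isolated temperatures.

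\bigskip
\noindent{\bf AMS 2020 Mathematics Subject Classification:} 60H10; 35Q84; 35B40; 82C26

\noindent{\bf Keywords:} McKean--Vlasov SDEs; singular potentials; phase transitions; \L ojasiewicz inequality; Vlasov--Fokker--Planck equation; basins of attraction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a confining potential on $\mR^d$ and $K(x,x')=K(x',x)$ an interaction potential. Write $K\rho(x):=\int K(x,x')\rho(\dif x')$. We study the granular media equation
\begin{equation}\label{od}
\dif X_t=-\nabla(V+K\rho_t)(X_t)\,\dif t+\sqrt2\,\dif B_t,\qquad \rho_t=\cL_{X_t},
\end{equation}
and its kinetic counterpart with friction $\eta>0$,
\begin{equation}\label{kin}
\dif X_t=Y_t\,\dif t,\qquad
\dif Y_t=-\nabla(V+K\rho_t)(X_t)\,\dif t-\eta Y_t\,\dif t+\sqrt{2\eta}\,\dif B_t .
\end{equation}
Here $B$ is a Brownian motion and $\cL_\xi$ is the law of $\xi$. The temperature is normalized to one. Inverse temperature $\beta$ corresponds, after rescaling, to the pair $(\beta V,\beta K)$.

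\smallskip
Under suitable convexity or smallness conditions these equations have one invariant measure, which attracts all solutions; see e.g.\ \cite{CGM08,Vil09}. At low temperature several invariant measures usually coexist \cite{Daw83,CGPS20}. Two basic questions then arise.
\begin{center}
\emph{Does every solution still converge? If so, how fast, and to which invariant measure?}
\end{center}

\smallskip
Perturbative methods give local answers. Hua, Wang and Xie \cite{HWX26} treat singular coefficients, and prove that an invariant measure attracts a neighborhood when a convolution kernel attached to it is small. For other local criteria see \cite{Cor25,MR25}. A global picture beyond the phase transition is obtained in \cite{HWX26} for a Curie--Weiss model whose mean solves a closed ODE. Kinetic equations are left there for future work.

Free energy methods are global, but they only show that the limit set of a solution is a connected set of invariant measures \cite{Tug13a,Tug13b,DT18,CGW23}. Convergence follows if these measures are isolated. That property is hard to check, and it fails whenever a continuous symmetry is broken.

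The classical substitute for isolatedness is the \L ojasiewicz--Simon inequality \cite{Loj63,Sim83,Chi03}. It was applied to nonlocal free energies on bounded domains in \cite{FIP04,FLP07}. The closest result known to us is due to Choi, Jeong and Seo \cite{CJS25}, who prove convergence for \eqref{od} on the torus under analyticity assumptions on the potentials. This approach uses that the entropy is analytic on densities bounded away from zero, and there are no such probability densities on $\mR^d$. It also uses that the dissipation controls the whole gradient of the free energy, which is false for \eqref{kin}.

\smallskip
{\bf Main contributions.}
We remove both obstacles, and answer the two questions without any information on the invariant measures.

\smallskip
{\it (i) An entropy inequality at every temperature.}
Let $\cF$ be the free energy and $\sT\rho$ the Gibbs measure of the frozen potential $V+K\rho$. Theorem \ref{thm:LS} bounds the distance from $\cF(\rho)$ to a finite set by a power larger than $1/2$ of the relative entropy $H(\rho|\sT\rho)$. No lower bound on $\rho$ is needed. The point is to work with the potential $u=K\rho$ in place of $\rho$. A Gibbs measure depends analytically on its potential, however rough that potential is in space.

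\smallskip
{\it (ii) Convergence of every solution.}
Theorem \ref{thm:od} shows that each solution of \eqref{od} converges in entropy to one invariant measure, with a rate. It covers singular forces of $L^p$ type as in \cite{HWX26}, with no bound on their size.

\smallskip
{\it (iii) Kinetic dynamics.}
Theorem \ref{thm:kin} gives the same conclusion for \eqref{kin}. The forces may be discontinuous and superlinear, so the usual hypocoercive functionals are not available. We show instead that the free energy lost in a time window of fixed length controls the entropy relative to the frozen equilibrium.

\smallskip
{\it (iv) Phase portrait and phase diagram.}
Theorem \ref{thm:gen} shows that for a generic confinement all solutions of both equations converge exponentially. Theorem \ref{thm:basin} shows that for \eqref{od} the unstable invariant measures attract a negligible set of initial laws. Theorem \ref{thm:temp} shows that phase transitions are isolated in the temperature.

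\smallskip
The gradient structure cannot be dropped, since general McKean--Vlasov diffusions can have periodic laws \cite{Sch85}. Our results therefore do not contain those of \cite{HWX26} on non-symmetric kernels or law-dependent noise. Our polynomial exponent is not explicit.

\smallskip
Section 2 states the results, and Section 3 proves the entropy inequality. Section 4 derives a convergence principle and applies it to \eqref{od}. Section 5 treats \eqref{kin}. Section 6 concerns the phase portrait and the phase diagram.

\medskip
\noindent{\bf Notations.}
We identify absolutely continuous measures with their densities, and write $\rho(u)=\<\rho,u\>=\int u\,\dif\rho$ and $\<x\>=1+|x|$. Relative entropy is $H(\cdot|\cdot)$, the quadratic Wasserstein distance is $\cW_2$, and $\cN$ is the standard Gaussian law on $\mR^d$. The norm dual to bounded Lipschitz functions is $\|\cdot\|_{\rm BL}$, so that $\|\rho-\nu\|_{\rm BL}\leq\cW_2(\rho,\nu)$. We set
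\[
\|g\|_{\widetilde L^p}:=\sup_{z\in\mR^d}\|g\|_{L^p(B_1(z))},\qquad \cK(\delta):=\<\delta,K\delta\>.
\]
The constants $c,C>0$ may differ at each occurrence.

\section{Assumptions and main results}

\subsection{Potentials and the entropy inequality}
We decompose
\[
V=V_0+V_1,\qquad K(x,x')=K_0(x,x')+K_1(x,x')+K_2(x-x'),
\]
where $K_0,K_1$ are symmetric and $K_2$ is even. The next two assumptions are in force throughout. In them $m\geq2$, $r\in[1,m)$, $\kappa>0$ and $p\in(d,\infty]\cap[2,\infty]$.

\begin{enumerate}
\item[$(\mathbf H_1)$]
\begin{enumerate}[(a)]
\item $V_0$ and $K_0$ are $C^1$, the function $V_0+K_0(\cdot,x')-\frac\kappa2|\cdot|^2$ is convex for each $x'$, and
\[
|\nabla V_0(x)|\leq C\<x\>^{m-1},\qquad |\nabla_xK_0(x,x')|\leq C\<x\>^{r-1}\<x'\>^r .
\]
\item $V_1$ and $K_1$ are continuous, and $\|\nabla V_1\|_{\widetilde L^p}+\sup_{x'}\|\nabla_xK_1(\cdot,x')\|_{\widetilde L^p}<\infty$.
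\item $K_2\in W^{1,1}(\mR^d)$.
\end{enumerate}
\smallskip
\item[$(\mathbf H_2)$] $V_0(x)\geq\kappa|x|^m-C$ and $V_0(x)+V_0(x')+K_0(x,x')\geq\kappa(|x|^m+|x'|^m)-C$.
\end{enumerate}

\smallskip
The terms $V_1,K_1,K_2$ may be arbitrarily large. Thus the convexity in (a) does not limit the number or the depth of the wells.

\begin{example}\label{ex}
(a) $V=a|x|^2/2$ with $a>0$, and any continuous symmetric $K$ with $\sup_{x'}\|\nabla_xK(\cdot,x')\|_{L^p}<\infty$. This is the gradient case of the $L^p$ model in \cite[Section 2.3]{HWX26}.

(b) $V$ a polynomial of degree $m\geq4$ with $\nabla^2V\geq c|x|^{m-2}-C$, and $K=\psi(x-x')$ with $\psi$ an even polynomial of lower degree whose Hessian is bounded below. Take $V_1=-A\sqrt{1+|x|^2}$ with $A$ large. This includes the double-well model of \cite{Daw83} and its multi-well versions in any dimension.

(c) Either of these, plus any multiple of $\log|x-x'|$ when $d\geq2$, or of $|x-x'|^{-s}$ with $0<s<d-1$. The part near the diagonal is $K_2$, and the rest is Lipschitz.
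\end{example}

Let $\sP_M$ be the set of probability densities $\rho$ with $\rho(|x|^m)\leq M$ and, \emph{only if $K_2\neq0$}, with $\|\rho\|_\infty\leq M$. Put $\sP_\infty:=\bigcup_M\sP_M$. Define
\[
\cF(\rho):=\int\rho\log\rho+\rho(V)+\tfrac12\cK(\rho),\qquad
\Gamma(u):=\frac{\e^{-V-u}}{\int\e^{-V-u}},
\]
\[
\sT\rho:=\Gamma(K\rho),\qquad h(\rho):=H(\rho|\sT\rho),\qquad
\sE:=\{\rho\in\sP_\infty:\sT\rho=\rho\}.
\]
If $\rho_*\in\sE$, then $\rho_*$ is invariant for \eqref{od} and $\rho_*\otimes\cN$ is invariant for \eqref{kin}. The second variation of $\cF$ at $\rho_*$ is
\[
Q(\varphi):=\rho_*(\varphi^2)+\cK(\varphi\rho_*),
\]
where $\varphi$ is continuous, has polynomial growth and satisfies $\rho_*(\varphi)=0$. We call $\rho_*$ \emph{non-degenerate} if $Q$ has trivial kernel, \emph{stable} if $Q$ is positive definite, and \emph{unstable} if $Q$ takes a negative value. A non-degenerate equilibrium is either stable or unstable.

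The following condition holds in Example \ref{ex}(a),(b). It is assumed only where stated.
\begin{enumerate}
\item[$(\mathbf H_3)$] $K_2=0$, and $|K_0(x,x')|\leq C(\<x\>^s+\<x'\>^s)$ for some $s\in[1,m)$.
\end{enumerate}

\begin{theorem}[Entropic \L ojasiewicz inequality]\label{thm:LS}
Let $M>0$.
\begin{enumerate}[(i)]
\item There are a finite set $\cC\subset\mR$, an exponent $\alpha\in(\frac12,1]$ and $C<\infty$ such that
\begin{equation}\label{LS}
\operatorname{dist}\big(\cF(\rho),\cC\big)\leq C\big(h(\rho)+h(\rho)^\alpha\big),\qquad\rho\in\sP_M .
\end{equation}
In particular, $\cF$ takes finitely many values on $\sE\cap\sP_M$.
\item If $\rho_*\in\sE$ is non-degenerate, then $|\cF(\rho)-\cF(\rho_*)|\leq Ch(\rho)$ for all $\rho\in\sP_M$ in a weak neighborhood of $\rho_*$.
\item Under $(\mathbf H_3)$, $\sE\subset\sP_{M_0}$ for some $M_0$, and $\alpha$ can be chosen independently of $M$.
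\end{enumerate}
\end{theorem}

\begin{remark}
When $\cK$ is positive semidefinite, the bound $\cF-\min\cF\leq h$ is known from \cite{Chi22,NWS22}. Local bounds of this kind near minimizers are studied in \cite{MR25}. Their relation to functional inequalities for particle systems is the subject of \cite{BBD25,Mon26}. The new feature of \eqref{LS} is that it holds for every model in our class and at all equilibria, including degenerate ones and saddles.
\end{remark}

\subsection{Convergence of every solution}

\begin{definition}
A weak solution of \eqref{od} or \eqref{kin} is \emph{admissible} if for every $T<\infty$,
\[
\sup_{t\leq T}\mE|X_t|^{2m-2}<\infty,\qquad\int_0^T|\nabla(V+K\rho_t)(X_t)|^2\dif t<\infty\quad\text{a.s.}
\]
For \eqref{kin} we also require $\sup_{t\leq T}\mE|Y_t|^2<\infty$. If $K_2\neq0$, we require in addition $\sup_{t\geq0}\|\rho_t\|_\infty<\infty$.
\end{definition}

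When $K_2=0$, these conditions are local in time, and the initial law may be singular. When $K_2\neq0$, some restriction is needed, because attractive Coulomb forces can cause blow-up. Uniqueness of solutions is not used in the next two theorems.

\begin{theorem}[Overdamped dynamics]\label{thm:od}
For every admissible solution of \eqref{od} there are $\rho_\infty\in\sE$ and $C,\sigma>0$ such that
\[
H(\cL_{X_t}|\rho_\infty)+\cW_2(\cL_{X_t},\rho_\infty)^2\leq Ct^{-\sigma},\qquad t\geq1 .
\]
If $\rho_\infty$ is non-degenerate, the decay is exponential. Under $(\mathbf H_3)$, $\sigma$ depends only on $V$ and $K$.
\end{theorem}

\begin{theorem}[Kinetic dynamics]\label{thm:kin}
Assume $p=\infty$ and $r<1+m/2$, and let $\eta>0$. For every admissible solution of \eqref{kin} there are $\rho_\infty\in\sE$ and $C,\sigma>0$ such that
\[
H\big(\cL_{(X_t,Y_t)}\,\big|\,\rho_\infty\otimes\cN\big)+\cW_2(\cL_{X_t},\rho_\infty)^2\leq Ct^{-\sigma},\qquad t\geq1 .
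\]
If $\rho_\infty$ is non-degenerate, the decay is exponential. Under $(\mathbf H_3)$, $\sigma$ depends only on $V$ and $K$.
\end{theorem}

\begin{remark}
(i) One may take $\sigma=(2\alpha-1)/(1-\alpha)$ when $\alpha<1$. By Lemma \ref{lem:basic}(ii), $\rho_t$ also converges in total variation with any weight $\<x\>^q$, $q<m$.

(ii) The noise is essential. Without it, and with $K=0$, \eqref{od} is the gradient flow of $V$. Its trajectories need not converge even when $V$ is $C^\infty$.
\end{remark}

\subsection{Phase portrait and phase diagram}
Slow convergence is exceptional in the following sense.

\begin{theorem}[Generic exponential convergence]\label{thm:gen}
There is a dense $G_\delta$ set of $U\in C_b^1(\mR^d)$ for which the model $(V+U,K)$ has only non-degenerate equilibria, and finitely many in each $\sP_M$. For such $U$, every solution in Theorems \ref{thm:od} and \ref{thm:kin} converges exponentially.
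\end{theorem}

We next ask which equilibria are reached. Assume:
\begin{enumerate}
\item[$(\mathbf H_4)$] $r=1$, $p=\infty$ and $K_2=0$.
\end{enumerate}
This allows all Lipschitz interactions. It also allows $\frac a2|x-x'|^2$, once $\frac a2|x|^2$ is moved into $V$. Let $\gamma:=\Gamma(0)$ and $\mH:=L^2(\gamma)$, and let $\mH_0$ be the subspace of mean-zero functions. Our phase space is the complete metric space
\[
\sD:=\{f\in\mH: f\geq0,\ \gamma(f)=1\}.
\]
Each initial law $f\gamma$ with $f\in\sD$ generates an admissible solution of \eqref{od}, unique in law (Lemma \ref{lem:flow}). Let $\sD_{\rm u}$ and $\sD_{\rm s}$ be the sets of $f$ whose limit is unstable and stable, respectively.

\begin{theorem}[Basins of attraction]\label{thm:basin}
Assume $(\mathbf H_4)$.
\begin{enumerate}[(i)]
\item The basin of each stable equilibrium is open in $\sD$.
\item The set $\sD_{\rm u}$ is meagre in $\sD$. It is also null in the following sense. Let $f_0\in\sD$, and let $g_1,g_2,\dots\in\mH_0$ have dense span and satisfy $\sum_k\|g_k\|_\infty\leq\operatorname{ess\,inf}f_0$. If $\xi_k$ are independent and uniform on $[-1,1]$, then $f_0+\sum_k\xi_kg_k\notin\sD_{\rm u}$ almost surely.
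\item If all equilibria are non-degenerate, as for the generic models of Theorem \ref{thm:gen}, then $\sD_{\rm s}$ is open and dense in $\sD$.
\end{enumerate}
\end{theorem}

Finally, let $\sE_\beta$ and $\cF_\beta$ be the objects attached to $(\beta V,\beta K)$.

\begin{theorem}[Phase transitions are isolated]\label{thm:temp}
Assume $(\mathbf H_3)$, and let $I\subset(0,\infty)$ be a compact interval. Then $\{(\beta,\rho):\beta\in I,\ \rho\in\sE_\beta\}\subset I\times L^1$ is homeomorphic to a compact subanalytic subset of some $\mR^N$. Moreover, there is a finite set $J\subset I$ such that, on each component of $I\setminus J$, the family $(\sE_\beta)$ is topologically trivial and $\beta\mapsto\min\cF_\beta$ is analytic. In particular the number of equilibria, finite or not, is constant on each component.
\end{theorem}

\section{The entropic \L ojasiewicz inequality}

\subsection{Properties of the Gibbs map}
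Fix $q\in(r,m)$ and put $w:=\<x\>^q$. Let $\mX$ be the Banach space of continuous functions with $\|u\|_\mX:=\sup|u|/w<\infty$. For a signed density $\delta$ and $s\in[2,\infty]$, set
\[
\|\delta\|_{(s)}:=\begin{cases}\|w\delta\|_{L^1},&K_2=0,\\ \|w\delta\|_{L^1}+\|\delta\|_{L^s},&K_2\neq0.\end{cases}
\]
Let $\mY$ be the space with norm $\|\cdot\|_{(\infty)}$. By interpolation, $\|\delta\|_{(2)}\leq C\|\delta\|_{(s)}$.

We call a family of vector fields \emph{controlled} if its members can be written as $g_0+g_1$ with $|g_0|\leq C\<x\>^{m-1}$ and $\|g_1\|_{\widetilde L^p}\leq C$, for one constant $C$. By $(\mathbf H_1)$, $\nabla V$ and the fields $\nabla K\delta$ with $\|\delta\|_\mY\leq1$ form such a family. Morrey's inequality and symmetry give
\begin{equation}\label{growth}
|V_1(x)|\leq C\<x\>,\quad |K_1(x,x')|\leq C(\<x\>+\<x'\>),\quad |K_0(x,x')|\leq C\<x\>^r\<x'\>^r.
\end{equation}
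With $(\mathbf H_2)$ and the bound $\int\rho\log\rho\geq-\rho(|x|)-C$, we obtain
\begin{align}
\Gamma(u)&\leq C\e^{-c|x|^m}\quad\text{uniformly on bounded subsets of }\mX,\label{tail}\\
\cF(\rho)&\geq c\,\rho(|x|^m)-C-\|K_2\|_{L^1}\|\rho\|_\infty.\label{coer}
\end{align}
The last term is absent when $K_2=0$. Expanding $\log\sT\rho$ and using the symmetry of $K$, we get, for $\rho,\nu\in\sP_\infty$ with finite entropy,
\begin{equation}\label{id}
\cF(\nu)-\cF(\rho)=H(\nu|\sT\rho)-h(\rho)+\tfrac12\cK(\nu-\rho).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $M>0$ and $\rho,\nu\in\sP_M$. The constants below may depend on $M$.
\begin{enumerate}[(i)]
\item $K:\mY\to\mX$ is compact, and $\Gamma:\mX\to\mY$ is real analytic with
\begin{equation}\label{dG}
D\Gamma(u)v=-\big(v-\<\Gamma(u),v\>\big)\Gamma(u).
\end{equation}
The map $K$ is continuous from $\sP_M$ with the weak topology to $\mX$, and $\sT\sP_M\subset\sP_{M'}$ for some $M'$.
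\item $\|\nu-\sT\rho\|_{(2)}^2\leq CH(\nu|\sT\rho)$.
\item For each $\eps>0$, $|\cK(\delta)|\leq\eps\|\delta\|_{(2)}^2+C_\eps\|\delta\|_{\rm BL}^2$. In particular $|\cK(\delta)|\leq C\|\delta\|_{(2)}^2$.
\item If $s\in[2,\infty]$ and $1/s'=(1/s-1/d)_+$, then
\[
\|\sT\rho-\sT\nu\|_{(s')}\leq C\|\rho-\nu\|_{(s)},\qquad H(\sT\rho|\sT\nu)\leq C\|\rho-\nu\|_{(2)}^2 .
\]
\item The measures $\sT\rho$, $\rho\in\sP_M$, satisfy a logarithmic Sobolev inequality with a common constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\|\delta\|_\mY\leq1$, then $|K\delta|\leq C\<x\>^r$, and these functions are locally equi-H\"older. Since $r<q$, the Arzel\`a--Ascoli theorem gives compactness. For every $\lambda>0$ we have $\|w^n\e^{-V}\|_\mY\leq n!\lambda^{-n}\|\e^{\lambda w-V}\|_\mY<\infty$. Hence the power series of $u\mapsto\e^{-V-u}\in\mY$ converges everywhere, and $\Gamma$ is analytic. If $\rho_n\Rightarrow\rho$ in $\sP_M$, then $K\rho_n\to K\rho$ pointwise, hence in $\mX$ by compactness. The last claim follows from \eqref{tail}.

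(ii) Write $\pi=\sT\rho$ and $H=H(\nu|\pi)$. The weighted Pinsker inequality \cite{BV05} states that
\[
\|w(\nu-\pi)\|_{L^1}\leq\big(\tfrac32+\log\pi(\e^{2w})\big)\big(\sqrt H+\tfrac12H\big).
\]
The left side is also bounded by a constant, so it is at most $C\sqrt H$. If $K_2\neq0$, both densities are bounded, and $\|\nu-\pi\|_{L^2}^2\leq C\|\sqrt\nu-\sqrt\pi\|_{L^2}^2\leq CH$.

(iii) By \eqref{growth}, $(K_0+K_1)/(w\otimes w)$ is continuous and vanishes at infinity. Choose $G\in C_c^\infty(\mR^{2d})$ with $|K_0+K_1-G|\leq\eps\,w\otimes w$, and $G_2\in C_c^\infty(\mR^d)$ with $\|K_2-G_2\|_{L^1}\leq\eps$. The two errors contribute at most $\eps\|\delta\|_{(2)}^2$. The smooth kernels contribute at most $C_\eps\|\delta\|_{\rm BL}^2$.

(iv) Let $\delta=\rho-\nu$, and write $v:=K\delta=v'+v''$ with $v''=K_2*\delta$. Sobolev's embedding gives $K_2\in L^1\cap L^{d/(d-1)}$. By Young's inequality, $\|v'\|_\mX+\|v''\|_{L^{s'}}\leq C\|\delta\|_{(s)}$. Integrating \eqref{dG} along the segment from $K\nu$ to $K\rho$ and using \eqref{tail} gives the first bound. For the second,
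\[
H(\sT\rho|\sT\nu)+H(\sT\nu|\sT\rho)=-\<\sT\rho-\sT\nu,v\>\leq C\|\sT\rho-\sT\nu\|_{(2)}\|\delta\|_{(2)} .
\]

(v) We use Miclo's trick, see \cite{BGMZ18}. Write $V+K\rho=(V_0+K_0\rho)+U$, where $\|\nabla U\|_{\widetilde L^p}\leq C$. Let $U^\ell$ be a mollification of $U$ at scale $\ell\geq1$. Then $|\nabla^2U^\ell|\leq C/\ell$ and $|U-U^\ell|\leq C\ell$. For large $\ell$, the function $V_0+K_0\rho+U^\ell$ is $\kappa/2$-convex. The Bakry--\'Emery criterion and the Holley--Stroock perturbation lemma \cite{BGL14} give the claim.
\end{proof}

\subsection{Reduction to finite dimensions}
Define analytic maps on $\mX$ by
\[
\cM(u):=u-K\Gamma(u),\qquad
\Phi(u):=\cF(\Gamma(u))=-\log\int\e^{-V-u}-\<\Gamma(u),u\>+\tfrac12\cK(\Gamma(u)).
\]
The map $\Gamma$ is a bijection from the zeros of $\cM$ onto $\sE$, with inverse $K$. By the symmetry of $K$,
\begin{equation}\label{dPhi}
D\Phi(u)v=-\<D\Gamma(u)v,\cM(u)\> .
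\end{equation}
Let $u_*=K\rho_*$ be a zero. Then $D\cM(u_*)v=v+K(\varphi\rho_*)$ with $\varphi=v-\rho_*(v)$, which is a compact perturbation of the identity. A function $\varphi$ lies in the kernel of $Q$ exactly when $\varphi+K(\varphi\rho_*)$ is constant. Hence $D\cM(u_*)$ is invertible if and only if $\rho_*$ is non-degenerate.

The next lemma is Simon's reduction \cite{Sim83}, with $\cM$ in place of the gradient.

\begin{lemma}\label{lem:simon}
Let $\cM(u_*)=0$. There is $\alpha\in(\frac12,1]$ such that $|\Phi(u)-\Phi(u_*)|\leq C\|\cM(u)\|_\mX^{2\alpha}$ near $u_*$. If $D\cM(u_*)$ is invertible, one may take $\alpha=1$.
\end{lemma}

\begin{proof}
Choose a finite-rank operator $P$ such that $D\cM(u_*)+P$ is invertible, with $P=0$ if possible. The map $u\mapsto\cM(u)+P(u-u_*)$ has an analytic local inverse $\Psi$ with $\Psi(0)=u_*$. Given $u$ near $u_*$, put $\xi=P(u-u_*)$ and $\tilde u=\Psi(\xi)$. Since $u=\Psi(\xi+\cM(u))$, we have $\|u-\tilde u\|\leq C\|\cM(u)\|$. Therefore $\|\cM\|\leq C\|\cM(u)\|$ on the segment from $u$ to $\tilde u$. By \eqref{dPhi},
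\[
|\Phi(u)-\Phi(\tilde u)|\leq C\|\cM(u)\|^2 .
\]
If $P=0$, then $\tilde u=u_*$ and we are done. Otherwise let $\phi$ be the restriction of $\Phi\circ\Psi$ to the range of $P$. It is an analytic function of finitely many variables, and $|\nabla\phi(\xi)|\leq C\|\cM(\tilde u)\|\leq C\|\cM(u)\|$ by \eqref{dPhi}. \L ojasiewicz's inequality \cite{Loj63} gives $\alpha\in(\frac12,1]$ with $|\phi(\xi)-\phi(0)|\leq C|\nabla\phi(\xi)|^{2\alpha}$ near $0$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:LS}}]
Let $\rho\in\sP_M$ with $h:=h(\rho)<\infty$, and put $\rho_j:=\sT^j\rho$ for $0\leq j\leq d+1$. All these densities lie in one set $\sP_{M'}$. Define $s_j$ by $1/s_j=(1/2-j/d)_+$, so that $s_d=\infty$. By Lemma \ref{lem:basic}(ii),(iv) and induction,
\[
\|\rho_j-\rho_{j+1}\|_{(s_j)}^2+h(\rho_j)\leq Ch,\qquad0\leq j\leq d .
\]
Then \eqref{id} and Lemma \ref{lem:basic}(iii) give $|\cF(\rho_{j+1})-\cF(\rho_j)|\leq Ch$. Set $u:=K\rho_d$. Since $\Phi(u)=\cF(\rho_{d+1})$ and $\cM(u)=K(\rho_d-\rho_{d+1})$,
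\begin{equation}\label{transfer}
|\cF(\rho)-\Phi(u)|+\|\cM(u)\|_\mX^2\leq Ch .
\end{equation}

(i) The closure $\mX_{M'}$ of $K\sP_{M'}$ in $\mX$ is compact. Cover the zeros of $\cM$ in $\mX_{M'}$ by finitely many open neighborhoods from Lemma \ref{lem:simon}. Let $\cC$ consist of $0$ and the values of $\Phi$ at their centers. Let $\alpha$ be the smallest of their exponents, or $1$ if there are no zeros. On the rest of $\mX_{M'}$, $\Phi$ is bounded and $\|\cM\|$ is bounded below. Hence $\operatorname{dist}(\Phi,\cC)\leq C\|\cM\|^{2\alpha}$ on $\mX_{M'}$, and \eqref{transfer} gives \eqref{LS}.

(ii) Enlarge $M$ so that $\rho_*\in\sP_M$. If $\rho\in\sP_M$ is weakly close to $\rho_*$, then $u$ is close to $K\rho_*$ by Lemma \ref{lem:basic}(i). Apply Lemma \ref{lem:simon} with $\alpha=1$, and then \eqref{transfer}.

(iii) Let $\rho\in\sE$. Taking $\nu=\cN$ in \eqref{id}, we get $\cF(\rho)\leq\cF(\cN)-\frac12\cK(\cN-\rho)\leq C\rho(\<x\>^s)$. As $s<m$, \eqref{coer} bounds $\rho(|x|^m)$. So the whole zero set of $\cM$ is compact, and one finite cover serves for all $M$.
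\end{proof}

\section{Convergence principle and overdamped dynamics}

\subsection{A convergence principle}
We treat both equations at once. Let $\mu$ be a law on the state space, with position marginal $\rho$. Put $\hat\rho:=\rho$ for \eqref{od} and $\hat\rho:=\rho\otimes\cN$ for \eqref{kin}, and define
\[
\cF(\mu):=\cF(\rho)+H(\mu|\hat\rho),\qquad h(\mu):=H\big(\mu\,\big|\,\widehat{\sT\rho}\big)=h(\rho)+H(\mu|\hat\rho).
\]
The same nonnegative term is added to $\cF$ and to $h$, so Theorem \ref{thm:LS} remains true for $\mu$. Identity \eqref{id} becomes
\begin{equation}\label{id2}
\cF(\mu')-\cF(\mu)=H\big(\mu'\,\big|\,\widehat{\sT\rho}\big)-h(\mu)+\tfrac12\cK(\rho'-\rho).
\end{equation}
Consider a curve $(\mu_t)_{t\geq1}$ with finite free energy, and with $\sup_t\|\rho_t\|_\infty<\infty$ if $K_2\neq0$. We use two conditions.
\begin{enumerate}
\item[$(\mathbf D_1)$] $\cW_2(\rho_s,\rho_t)^2\leq C(t-s)\big(\cF(\mu_s)-\cF(\mu_t)\big)$ for all $1\leq s<t$.
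\item[$(\mathbf D_2)$] For some $T>0$, $\inf_{s\in[t,t+T]}h(\mu_s)\leq C\big(\cF(\mu_t)-\cF(\mu_{t+T})\big)$ for all $t\geq1$.
\end{enumerate}
Condition $(\mathbf D_1)$ makes $\cF(\mu_t)$ non-increasing. By \eqref{coer}, it therefore implies
\begin{equation}\label{apriori}
\rho_t\in\sP_M\quad\text{and}\quad\int\rho_t\log\rho_t\leq M\qquad\text{for some $M$ and all }t\geq1 .
\end{equation}

\begin{proposition}\label{prop:conv}
Assume $(\mathbf D_1)$ and $(\mathbf D_2)$, and let $\alpha$ be as in \eqref{LS}. There is $\rho_\infty\in\sE$ such that $H(\mu_t|\hat\rho_\infty)+\cW_2(\rho_t,\rho_\infty)^2$ is at most $Ct^{-(2\alpha-1)/(1-\alpha)}$ if $\alpha<1$. This quantity decays exponentially if $\alpha=1$ or if $\rho_\infty$ is non-degenerate.
\end{proposition}

\begin{proof}
{\it Step 1. Decay of the free energy.}
Let $\cF_\infty:=\lim\cF(\mu_t)$ and $a(t):=\cF(\mu_t)-\cF_\infty$. By $(\mathbf D_2)$, $h(\mu_{s_n})\to0$ along some sequence $s_n\to\infty$. So $\cF_\infty\in\cC$, and $\operatorname{dist}(\cF(\mu_s),\cC)=a(s)$ for large $s$. Now \eqref{LS} and $(\mathbf D_2)$ give
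\[
a(t+T)^{1/\alpha}\leq C\big(a(t)-a(t+T)\big)\qquad\text{for large }t .
\]
If $\alpha=1$, then $a$ decays exponentially. Otherwise put $b:=1/\alpha-1\in(0,1)$; we may assume that $a$ never vanishes. If $a(t)\leq2a(t+T)$, then
\[
a(t+T)^{-b}-a(t)^{-b}\geq b\,a(t)^{-1-b}\big(a(t)-a(t+T)\big)\geq c .
\]
If $a(t)>2a(t+T)$, the same difference is at least $(2^b-1)a(1)^{-b}$. Hence $a(t)\leq Ct^{-1/b}$.

\smallskip
{\it Step 2. Existence of the limit.}
For $\alpha<1$, $(\mathbf D_1)$ gives $\cW_2(\rho_t,\rho_{t'})^2\leq Ct^{1-1/b}$ whenever $t\leq t'\leq2t$. Since $1/b>1$, summation over dyadic intervals shows that $\rho_t$ has a $\cW_2$-limit $\rho_\infty$, and that
\[
\cW_2(\rho_t,\rho_\infty)^2\leq Ct^{1-1/b}=Ct^{-(2\alpha-1)/(1-\alpha)} .
\]
For $\alpha=1$, summation over unit intervals gives exponential convergence. By \eqref{apriori}, $\rho_\infty$ has a density and lies in $\sP_M$. Pinsker's inequality gives $\|\rho_{s_n}-\sT\rho_{s_n}\|_{L^1}\to0$, and $\sT\rho_{s_n}\to\sT\rho_\infty$ by Lemma \ref{lem:basic}(i). Thus $\rho_\infty\in\sE$.

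\smallskip
{\it Step 3. Entropy.}
By \eqref{id2} and Lemma \ref{lem:basic}(ii),(iii),
\[
H(\mu_t|\hat\rho_\infty)=a(t)-\tfrac12\cK(\rho_t-\rho_\infty)\leq a(t)+\tfrac12H(\mu_t|\hat\rho_\infty)+C\cW_2(\rho_t,\rho_\infty)^2 .
\]
This proves the entropy bound. If $\rho_\infty$ is non-degenerate, Theorem \ref{thm:LS}(ii) applies at all large times, and we repeat the argument with $\alpha=1$.
\end{proof}

\subsection{A chain rule for rough potentials}

\begin{lemma}\label{lem:chain}
Let $(\rho_\tau)_{\tau\in[s,t]}$ be a weakly continuous curve in some $\sP_M$, with bounded moments of order $2m-2$. Suppose that $\partial_\tau\rho+\operatorname{div}(\rho v)=0$ with $v\in L^2(\rho_\tau\dif\tau)$, and that
\begin{equation}\label{kry}
\int_s^t\rho_\tau(|g_\tau|^2)\,\dif\tau\leq C\sup_\tau\|g_\tau\|_{\widetilde L^p}^2\qquad\text{for all measurable }g .
\end{equation}
Then, for every continuous $u$ with controlled gradient,
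\[
\rho_t(u)-\rho_s(u)=\int_s^t\rho_\tau(\nabla u\cdot v_\tau)\,\dif\tau,\qquad
\tfrac12\cK(\rho_t)-\tfrac12\cK(\rho_s)=\int_s^t\rho_\tau(\nabla K\rho_\tau\cdot v_\tau)\,\dif\tau .
\]
\end{lemma}

\begin{proof}
Let $g^n_\tau$ be a controlled family converging to $g$ in the sense of distributions in $(\tau,x)$. It is bounded in $L^2(\rho_\tau\dif\tau)$ by \eqref{kry} and the moment bound. It is also bounded in $L^2_{\rm loc}(\dif x\,\dif\tau)$. Hence $\iint g^n\cdot\phi\rho\to\iint g\cdot\phi\rho$ whenever $\phi\rho$ is bounded with compact support. Such $\phi$ are dense, so $g^n\to g$ weakly in $L^2(\rho_\tau\dif\tau)$.

The first formula holds for $u\in C_c^\infty$. For general $u$, mollify at scale $1/n$ and cut off at scale $n$. The resulting gradients form a controlled family, so we may pass to the limit.

For the second formula, take a partition $(t_i)$ of $[s,t]$ and put $u_i=\frac12K(\rho_{t_i}+\rho_{t_{i+1}})$. By symmetry,
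\[
\tfrac12\cK(\rho_t)-\tfrac12\cK(\rho_s)=\sum_i\<\rho_{t_{i+1}}-\rho_{t_i},u_i\>=\sum_i\int_{t_i}^{t_{i+1}}\rho_\tau(\nabla u_i\cdot v_\tau)\,\dif\tau .
\]
The map $\tau\mapsto K\rho_\tau\in\mX$ is continuous. So the first paragraph applies as the mesh tends to zero.
\end{proof}

\subsection{Proof of the overdamped theorem}
We use two standard facts.

\smallskip
{\it Girsanov bound} (see \cite{Fol86,Leo12}). Let $\mP$ be the path law of a weakly well-posed SDE with noise $\Sigma\,\dif B$. Let $\mQ$ be the law of a process solving the same equation with an extra adapted drift $\Sigma\zeta_t$. Then
\begin{equation}\label{gir}
H(\mQ|\mP)\leq H(\mQ_0|\mP_0)+\tfrac12\,\mE\int|\zeta_t|^2\dif t,
\end{equation}
where $\mQ_0,\mP_0$ are the initial laws.

\smallskip
{\it Entropy formula} (\cite{Fol86}; or \cite[Theorem 7.4.1]{BKRS15} with the chain rule in \cite[Chapter 10]{AGS08}). Let probability densities with bounded second moments solve $\partial_\tau\rho=\Delta\rho-\operatorname{div}(b\rho)$ on $[s,t]$. Assume that $b\in L^2(\rho_\tau\dif\tau)$ and that $\rho_s$ has finite entropy. Then $\nabla\log\rho\in L^2(\rho_\tau\dif\tau)$, and with $v=b-\nabla\log\rho$,
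\begin{equation}\label{ent}
\int\rho_t\log\rho_t-\int\rho_s\log\rho_s=\int_s^t\rho_\tau(\nabla\log\rho_\tau\cdot v_\tau)\,\dif\tau .
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{thm:od}}]
Fix $T<\infty$, and let $\mP$ be the law of $X_0+\sqrt2B$ on $[0,T]$. If $\sup_\tau\|g_\tau\|_{\widetilde L^p}\leq L$, the integral of $|g|^2$ along a Brownian path over a time interval of length $\delta\leq1$ has mean at most $CL^2\delta^{1-d/p}$, for any starting point. By Khasminskii's lemma,
\begin{equation}\label{khas}
\mE_\mP\exp\int_0^T|g_\tau(X_\tau)|^2\dif\tau\leq C_{L,T}.
\end{equation}

The drifts $b_\tau=-\nabla(V+K\rho_\tau)$, $\tau\leq T$, form a controlled family; write $b=g_0+g_1$. Let $\tau_n$ be the first time at which $\int_0^\cdot|b|^2$ reaches $n$, capped at $T$. Let $\mQ_n$ be the law of the process whose drift is switched off after $\tau_n$. Put $a_n:=\mE\int_0^{\tau_n}|g_1|^2<\infty$. The variational formula for entropy, \eqref{khas} and \eqref{gir} give
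\[
a_n\leq H(\mQ_n|\mP)+C\leq\tfrac12\mE\int_0^T|g_0|^2+\tfrac12a_n+C .
\]
Hence $\mE\int_0^T|b|^2<\infty$, and the law of $X$ has finite entropy with respect to $\mP$.

This has two consequences. First, \eqref{kry} holds, by \eqref{khas} and homogeneity. Second, $\rho_t$ has finite entropy for $t>0$, since the time-$t$ marginal of $\mP$ has a bounded density. Adding \eqref{ent} to the formulas of Lemma \ref{lem:chain}, we obtain for $0<s<t$
\begin{equation}\label{diss}
\cF(\rho_s)-\cF(\rho_t)=\int_s^t\rho_\tau(|v_\tau|^2)\,\dif\tau,\qquad v_\tau=-\nabla\log\frac{\rho_\tau}{\sT\rho_\tau}.
\end{equation}
The continuity equation gives $\cW_2(\rho_s,\rho_t)^2\leq(t-s)\int_s^t\rho_\tau(|v_\tau|^2)\dif\tau$, see \cite[Theorem 8.3.1]{AGS08}. This is $(\mathbf D_1)$. By \eqref{apriori} and Lemma \ref{lem:basic}(v), $h(\rho_\tau)\leq C\rho_\tau(|v_\tau|^2)$ for almost every $\tau\geq1$. This gives $(\mathbf D_2)$ with a window of length one. Proposition \ref{prop:conv} and Theorem \ref{thm:LS}(iii) complete the proof.
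\end{proof}

\section{Kinetic dynamics}

Throughout this section $p=\infty$ and $r<1+m/2$. We write $z=(x,y)$, $\bar z=(x,-y)$, $Z_t=(X_t,Y_t)$ and $\mu_t=\cL_{Z_t}$.

\subsection{Hypercontractivity of the frozen semigroup}
Let $\sV_L$ be the set of locally Lipschitz functions $U$ with $U(0)=0$ and
\[
|\nabla U(x)|\leq L\<x\>^{m-1},\qquad x\cdot\nabla U(x)\geq L^{-1}|x|^m-L\qquad\text{a.e.}
\]
For $U\in\sV_L$, let $P_t$ be the Markov semigroup generated by
\[
\sL=y\cdot\nabla_x-(\nabla U+\eta y)\cdot\nabla_y+\eta\Delta_y,
\]
and let $\pi\propto\e^{-U(x)-|y|^2/2}$. The corresponding SDE is weakly well posed, by Girsanov's theorem and the Lyapunov bound below.

\begin{proposition}\label{prop:hyp}
There is $T=T(L,m,d,\eta)$ such that $\|P_Tf\|_{L^4(\pi)}\leq\|f\|_{L^2(\pi)}$ for all $U\in\sV_L$ and all bounded measurable $f$.
\end{proposition}

Hypercontractivity for kinetic equations with Lipschitz dissipative drifts is due to Wang \cite{Wan17}. Our last step is the classical tightening argument, which is also used there. To treat rough superlinear forces we use the following local estimate. It is proved in \cite{GIMV19} with the $L^2$ norm, and in \cite{GM22} with any positive exponent. If $f\geq0$ is a smooth solution of
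\[
\partial_tf+y\cdot\nabla_xf=\eta\Delta_yf+b\cdot\nabla_yf\quad\text{in }Q_1=(-1,0]\times B_1\times B_1,\qquad|b|\leq\Lambda,
\]
then
\begin{equation}\label{moser}
f(0,0,0)\leq C(d,\eta,\Lambda)\|f\|_{L^1(Q_1)} .
\end{equation}

\begin{proof}
It suffices to treat smooth $U$, with constants depending only on $L,m,d,\eta$. Indeed, up to additive constants, the mollifications $U_n$ of a general $U$ lie in one class $\sV_{L'}$. Their gradients converge a.e.\ and locally boundedly. Girsanov's formula up to the exit from a ball, together with the uniform non-explosion given by Step 1, shows that $P^{(n)}_Tf\to P_Tf$ pointwise.

For smooth $U$, the transition density $p_t(z,z')$ is smooth and $\pi$ is invariant. The kernel $k_t(z,z'):=p_t(z,z')/\pi(z')$ satisfies $k_t(z,z')=k_t(\bar z',\bar z)$.

\smallskip
{\it Step 1. Exponential moments.}
Put $E:=U(x)+|y|^2/2+C_0$, with $C_0$ such that $E\geq1+c|x|^m+|y|^2/2$. Let $E_\eps:=E+\eps\,x\cdot y$, with $\eps>0$ so small that $|E_\eps-E|\leq E/9$. For $0\leq a\leq3/4$ and $\eps$ small enough,
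\begin{align*}
\sL E_\eps+a\eta|\nabla_yE_\eps|^2
&=-(\eta-\eps)|y|^2+\eta d-\eps\,x\cdot\nabla U-\eps\eta\,x\cdot y+a\eta|y+\eps x|^2\\
&\leq-\tfrac\eta8|y|^2+C\eps^2|x|^2-\eps\,x\cdot\nabla U+\eta d\leq-c_0E_\eps+C .
\end{align*}
With $a(s)=\frac34\e^{-c_0(t-s)}$, this gives $(\partial_s+\sL)\e^{a(s)E_\eps}\leq Ca(s)\e^{a(s)E_\eps}$ on $[0,t]$. Hence $P_t\e^{3E_\eps/4}\leq C\exp(\frac34\e^{-c_0t}E_\eps)$. We may therefore fix $t_0$ such that
\begin{equation}\label{expmom}
P_{t_0}\e^{2E/3}\leq C\e^{E/8}.
\end{equation}

\smallskip
{\it Step 2. A kernel bound.}
Fix $z$. The function $\e^{-\eta dt}p_t(z,\cdot)$ solves the equation preceding \eqref{moser}, with $b=\nabla U+\eta y$. Given $z'$, put $\ell=1/E(z')$ and consider the cylinder
\[
1-\ell^2<t\leq1,\qquad|x-x'-(t-1)y'|<\ell^3,\qquad|y-y'|<\ell .
\]
On it $\ell|b|\leq C$, and the integral of $p$ over it is at most $\ell^2$. After a Galilean translation and a rescaling, \eqref{moser} gives $p_1(z,z')\leq C\ell^{-4d}$. Thus $k_1(z,z')\leq CE(z')^{4d}\e^{E(z')}$. By the symmetry of $k_1$, the same bound holds with $E(z)$ in place of $E(z')$. Taking the geometric mean,
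\[
k_1(z,z')\leq C\e^{2(E(z)+E(z'))/3}.
\]
Put $t_1=2t_0+1$. Since $E(\bar z)=E(z)$, \eqref{expmom} yields
\[
k_{t_1}(z,z')=\iint P_{t_0}(z,\dif z_1)\,k_1(z_1,\bar z_2)\,P_{t_0}(\bar z',\dif z_2)\leq C\e^{(E(z)+E(z'))/8}.
\]
This is bounded in $L^4(\pi\otimes\pi)$. Hence $\|P_{t_1}\|_{L^2(\pi)\to L^4(\pi)}\leq C$.

\smallskip
{\it Step 3. Uniform mixing.}
Let $\mP^0_z$ be the law of the Gaussian process with $U=|x|^2/2$ started at $z$. For $z,z'$ in a given compact set there is $c_1>0$ such that $\mP^0_z(Z_1\in A)+\mP^0_{z'}(Z_1\notin A)\geq4c_1$ for all Borel sets $A$. Let $\Omega_R$ be the event that the path stays in $B_R$ up to time one. Choose $R$ so that $\mP^0_z(\Omega_R^c)\leq c_1$ on the compact set. Girsanov's theorem and the Cauchy--Schwarz inequality give $\mP_z^0(Z_1\in A,\,\Omega_R)^2\leq C_RP_1(z,A)$. Therefore
\[
P_1(z,A)+P_1(z',A^c)\geq2c_1^2/C_R .
\]
So the transition laws overlap uniformly on the level sets of $E_\eps$. Step 1 with $a=0$ gives $\sL E_\eps\leq-c_0E_\eps+C$. Harris' theorem \cite[Theorem 1.5]{HMS11} now yields $\|P_n(z,\cdot)-\pi\|_{\rm TV}\leq CE(z)\e^{-cn}$, with uniform constants.

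Thus $\|P_n-\pi\|_{L^\infty\to L^2}\leq C\e^{-cn}$. By interpolation with the $L^2\to L^2$ bound, $\|P_n-\pi\|_{L^4\to L^2}\leq C\e^{-cn/2}$. Since $P_{n+2t_1}-\pi=P_{t_1}(P_n-\pi)P_{t_1}$, we can fix $T$ with $\|P_T-\pi\|_{L^2\to L^4}\leq\frac12$.

\smallskip
{\it Step 4. Tightening.}
Write $f=a+g$ with $a=\pi(f)$, and put $N=\|P_Tg\|_4\leq\frac12\|g\|_2$. As $P_Tg$ has mean zero,
\[
\|P_Tf\|_4^4\leq a^4+6a^2N^2+4|a|N^3+N^4\leq a^4+8a^2N^2+3N^4\leq(a^2+\|g\|_2^2)^2 .\qedhere
\]
\end{proof}

\subsection{Dissipation of the free energy}
The next proof adapts F\"ollmer's time-reversal argument \cite{Fol86}. It requires no regularity of $\mu_t$.

\begin{lemma}\label{lem:kindiss}
Every admissible solution of \eqref{kin} satisfies $(\mathbf D_1)$.
\end{lemma}

\begin{proof}
View \eqref{kin} as the Gaussian equation with $U=|x|^2/2$, perturbed by the force $b_\tau(x)=x-\nabla(V+K\rho_\tau)(x)$. By admissibility, $\mE\int_0^t|b|^2<\infty$. The Gaussian transition densities are bounded, so \eqref{gir} shows that $\mu_t$ has finite entropy for $t>0$. With $\pi_0=\cN\otimes\cN$,
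\begin{equation}\label{Fkin}
\cF(\mu)=H(\mu|\pi_0)+\rho(V-|x|^2/2)+\tfrac12\cK(\rho)+\text{const}.
\end{equation}

Fix $0<s<t$. Let $\mQ$ be the law of $Z$ on $[s,t]$, and $\mP$ the law of the stationary Gaussian process. For $\xi\in C_c^\infty([s,t]\times\mR^d;\mR^d)$, put
\[
A:=\frac1{2\eta}\int_s^t\xi_\tau(X_\tau)\cdot\big(\dif Y_\tau+X_\tau\dif\tau-\eta Y_\tau\dif\tau\big)-\frac1{4\eta}\int_s^t|\xi_\tau(X_\tau)|^2\dif\tau .
\]
The first integral is defined pathwise, because $X$ is $C^1$. The law $\mP$ is invariant under reversing time and changing the sign of $Y$. This transformation turns $\e^A$ into a Girsanov density. Hence $\mE_\mP[\e^A|Z_t]=1$. For bounded $\varphi$, the variational formula for entropy and \eqref{gir} give
\[
\mu_t(\varphi)-\log\pi_0(\e^\varphi)+\mE_\mQ A\leq H(\mQ|\mP)\leq H(\mu_s|\pi_0)+\frac1{4\eta}\|b\|^2 .
\]
Here norms and scalar products are those of $L^2(\rho_\tau\dif\tau)$ on $[s,t]$. With $v_\tau(x):=\mE[Y_\tau|X_\tau=x]$, we have $4\eta\,\mE_\mQ A=2(\xi,b-2\eta v)-\|\xi\|^2$. Taking suprema over $\varphi$ and $\xi$,
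\[
H(\mu_t|\pi_0)+\eta\|v\|^2\leq H(\mu_s|\pi_0)+(b,v).
\]
Now $\partial_\tau\rho+\operatorname{div}(\rho v)=0$, and \eqref{kry} is trivial for $p=\infty$. By Lemma \ref{lem:chain} and \eqref{Fkin}, $\cF(\mu_t)+\eta\|v\|^2\leq\cF(\mu_s)$. Since $\cW_2(\rho_s,\rho_t)^2\leq(t-s)\|v\|^2$, the lemma follows.
\end{proof}

In particular \eqref{apriori} holds. The force is not Lipschitz in the law for $\cW_2$. The following estimate replaces that property.

\begin{lemma}\label{lem:force}
For each $\eps>0$ there is $C_\eps$ such that, for all $\rho,\nu\in\sP_M$ with entropy at most $M$,
\[
\nu\big(|\nabla K(\nu-\rho)|^2\big)\leq\eps\big(\|\nu-\rho\|_{(2)}^2+\|\sqrt\nu-\sqrt\rho\|_{L^2}^2\big)+C_\eps\cW_2(\nu,\rho)^2 .
\]
\end{lemma}

\begin{proof}
Put $\delta=\nu-\rho$. We approximate each force by a kernel $G(x,x')$ or $G(x-x')$ with $G\in C_c^\infty$. For such a kernel $|G\delta|\leq C_G\cW_2(\nu,\rho)$, so it remains to make the three errors small.

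Since $r-1<m/2$ and $r<q$, we can arrange $|\nabla_xK_0-G|\leq\eps\<x\>^{m/2}w(x')$. The error is then at most $C\eps^2\|w\delta\|_{L^1}^2$. For $K_2$, the error is at most $M\|\nabla K_2-G\|_{L^1}^2\|\delta\|_{L^2}^2$.

For $K_1$, write $\delta=(\sqrt\nu-\sqrt\rho)(\sqrt\nu+\sqrt\rho)$. By the Cauchy--Schwarz inequality the error is at most
\[
2\|\sqrt\nu-\sqrt\rho\|_{L^2}^2\iint|\nabla_xK_1-G|^2(x,x')\,\nu(x)(\nu+\rho)(x')\,\dif x\,\dif x' .
\]
Choose uniformly bounded $G_n\to\nabla_xK_1$ a.e. The densities $\nu\otimes(\nu+\rho)$ are tight and uniformly integrable, by the moment and entropy bounds. Hence the double integral tends to zero, uniformly in $\rho$ and $\nu$.
\end{proof}

\subsection{Proof of the kinetic theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm:kin}}]
By Proposition \ref{prop:conv}, Theorem \ref{thm:LS}(iii) and Lemma \ref{lem:kindiss}, it remains to prove $(\mathbf D_2)$.

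For $\rho\in\sP_M$, the function $\bar V=V_0+K_0\rho$ is convex, so $x\cdot\nabla\bar V\geq\bar V(x)-\bar V(0)\geq c|x|^m-C$. The rest of $V+K\rho$ is uniformly Lipschitz. Thus, up to additive constants, all the potentials $V+K\rho_t$, $t\geq1$, lie in one class $\sV_L$. Let $T$ be given by Proposition \ref{prop:hyp}.

Fix $t\geq1$. Let $P$ be the semigroup with potential $V+K\rho_t$, whose invariant measure is $\pi=\sT\rho_t\otimes\cN$. Put
\[
\Delta:=\cF(\mu_t)-\cF(\mu_{t+T}),\qquad H_s:=H(\mu_s|\pi),\qquad\bar H:=\sup_{s\in[t,t+T]}H_s,
\]
\[
J:=\frac1{4\eta}\int_t^{t+T}\rho_s\big(|\nabla K(\rho_s-\rho_t)|^2\big)\dif s .
\]
Note that $H_t=h(\mu_t)$, and that $\bar H<\infty$ by \eqref{id2}.

By \eqref{gir}, the law of $Z$ on $[t,t+T]$ has entropy at most $J$ relative to the frozen process started from $\mu_t$. Let $\varphi$ be bounded. Apply the variational formula for entropy, first to the path functional $\frac12\varphi(Z_{t+T})-\log P_T\e^{\varphi/2}(Z_t)$, and then to the pair $\mu_t,\pi$. With Proposition \ref{prop:hyp} we obtain
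\begin{align*}
\mu_{t+T}(\varphi)&\leq2J+\tfrac12\mu_t\big(\log(P_T\e^{\varphi/2})^4\big)\\
&\leq2J+\tfrac12H_t+2\log\|P_T\e^{\varphi/2}\|_{L^4(\pi)}\leq2J+\tfrac12H_t+\log\pi(\e^\varphi).
\end{align*}
Taking the supremum over $\varphi$,
\begin{equation}\label{contr}
H_{t+T}\leq\tfrac12H_t+2J .
\end{equation}

Let $s\in[t,t+T]$. Comparing both $\rho_s$ and $\rho_t$ with $\sT\rho_t$ and using Lemma \ref{lem:basic}(ii), we get
\[
\|\rho_s-\rho_t\|_{(2)}^2+\|\sqrt{\rho_s}-\sqrt{\rho_t}\|_{L^2}^2\leq C\bar H .
\]
By $(\mathbf D_1)$, $\cW_2(\rho_s,\rho_t)^2\leq C\Delta$. Hence Lemmas \ref{lem:basic}(iii) and \ref{lem:force}, together with \eqref{id2}, give for every $\eps>0$
\[
J\leq\eps\bar H+C_\eps\Delta,\qquad|H_s-H_t|\leq\Delta+\tfrac12|\cK(\rho_s-\rho_t)|\leq\eps\bar H+C_\eps\Delta .
\]
The constants do not depend on $t$. Take $\eps=1/24$. The second bound gives $\bar H\leq2H_t+C\Delta$. Then \eqref{contr} gives
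\[
H_t\leq H_{t+T}+\eps\bar H+C\Delta\leq\tfrac12H_t+3\eps\bar H+C\Delta\leq\tfrac34H_t+C\Delta .
\]
So $h(\mu_t)\leq C\Delta$, which proves $(\mathbf D_2)$.
\end{proof}

\section{Phase portrait and phase diagram}

\subsection{Generic non-degeneracy}

\begin{proof}[{\bf Proof of Theorem \ref{thm:gen}}]
We use a transversality argument. The equilibria of $(V+U,K)$ correspond to the zeros of $\cM(u,U):=u-K\Gamma(u+U)$. Let $\mathcal O_M$ be the set of $U\in C_b^1$ such that $D_u\cM$ is invertible at each zero in the compact set $\mX_M=\overline{K\sP_M}$. It is open by compactness. We show that it is dense.

Fix $U$ and a zero $u\in\mX_M$, and put $R=-KD\Gamma(u+U)$. The derivative of $\cM$ is $(v,\varphi)\mapsto(I+R)v+R\varphi$. The range of $I+R$ is closed and has finite codimension, and $\mX=(I+R)\mX+R\mX$. By \eqref{tail} and \eqref{dG}, $RC_c^\infty$ is dense in $R\mX$. So finitely many $\varphi_j\in C_c^\infty$ suffice to make the derivative onto. Surjectivity is an open condition, and the set of zeros in $\mX_M$ is compact. Hence one family $\varphi_1,\dots,\varphi_N$ works for all these zeros.

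Near them, the solutions $(u,a)$ of $\cM(u,U+\sum_ja_j\varphi_j)=0$ form a smooth $N$-dimensional manifold, covered by finitely many charts. It contains all solutions with $u\in\mX_M$ and $|a|$ small. By Sard's theorem, the projection $(u,a)\mapsto a$ has arbitrarily small regular values. Above a regular value $D_u\cM$ is injective, hence invertible. So $\mathcal O_M$ is dense.

The required set is $\bigcap_{M\in\mathbb N}\mathcal O_M$. Non-degenerate zeros are isolated, so each $\mX_M$ contains finitely many. Exponential convergence follows from Theorems \ref{thm:od} and \ref{thm:kin}.
\end{proof}

\subsection{Basins of attraction}
Assume $(\mathbf H_4)$. In this subsection $\|\cdot\|$ is the norm of $\mH=L^2(\gamma)$. Let $A=\nabla^*\nabla$ be the Dirichlet operator of $\gamma$, with form domain $\mH^1$. The proof of Lemma \ref{lem:basic}(v) gives a logarithmic Sobolev inequality for $\gamma$. Together with Rellich's theorem, it shows that $\mH^1\subset\mH$ is compact. Consequently
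\begin{equation}\label{ehr}
\|g\|^2\leq\eps\|\nabla g\|^2+C_\eps\|g\|_{L^1(\gamma)}^2 .
\end{equation}
Put $Gf:=\nabla K(f\gamma)$, so that $\|Gf\|_\infty\leq C\gamma(\<x\>|f|)\leq C\|f\|$. For $\rho_t=f_t\gamma$, the Fokker--Planck equation of \eqref{od} reads
\begin{equation}\label{pde}
\partial_tf+Af=-\nabla^*(f\,Gf).
\end{equation}
The right side is a bounded quadratic map from $\mH$ to the dual of $\mH^1$. By \cite[Chapter 3]{Hen81}, \eqref{pde} generates a smooth local semiflow $S_t$ on $\mH$. It preserves $\gamma(f)$, and its bounded orbits are relatively compact.

\begin{lemma}\label{lem:flow}
Let $f\in\sD$. Then $S_tf\in\sD$ exists for all $t\geq0$, and $(S_tf)\gamma$ is the law of the unique admissible solution of \eqref{od} started from $f\gamma$. The orbit converges in $\mH$. For each $t>0$, the space $DS_t(f)\mH_0$ is dense in $\mH_0$.
\end{lemma}

\begin{proof}
Write $f_t=S_tf$. Testing \eqref{pde} with the negative part of $f_t$ shows that $f_t\geq0$. All moments of $f_t\gamma$ are locally bounded in time. By the superposition principle \cite{Tre16}, these measures are the marginals of a weak solution of \eqref{od}, which is admissible on the interval of existence. For two admissible solutions, the Cauchy--Schwarz inequality gives $\|\nabla K(\rho_t-\rho_t')\|_\infty^2\leq CH(\rho_t|\rho_t')$ locally in time. So \eqref{gir} and Gronwall's lemma give uniqueness.

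By \eqref{diss} and \eqref{coer}, $\|Gf_t\|_\infty$ is bounded on the interval of existence. Hence $\frac{\dif}{\dif t}\|f_t\|^2\leq-\|\nabla f_t\|^2+C\|f_t\|^2\leq-\|f_t\|^2+C$, by \eqref{ehr}. The orbit is therefore global and relatively compact. It converges in $L^1(\gamma)$ by Theorem \ref{thm:od}, hence in $\mH$.

Suppose that $\psi_t$ is orthogonal to the range of $DS_t(f)$. Solve the adjoint linearized equation backwards from $\psi_t$:
\[
\partial_\tau\psi=A\psi+Gf_\tau\cdot\nabla\psi+G^*(f_\tau\nabla\psi),\qquad0\leq\tau\leq t .
\]
Then $\psi_0=0$ and $\|\partial_\tau\psi-A\psi\|\leq C\|\nabla\psi\|$. The backward uniqueness theorem for such inequalities \cite[Chapter III, Section 6]{Tem97}, applied in the variable $t-\tau$, says that a solution vanishing at the final time vanishes identically. So $\psi_t=0$, and $DS_t(f)$ has dense range in $\mH$. Since it preserves the mean, the last claim follows.
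\end{proof}

\begin{lemma}\label{lem:spec}
Let $\rho_*=f_*\gamma\in\sE$. The operator $DS_1(f_*)$ is compact on $\mH_0$. Its spectral radius is less than one if $\rho_*$ is stable, and greater than one if $\rho_*$ is unstable.
\end{lemma}

\begin{proof}
The linearized generator is sectorial with compact resolvent. So $DS_1(f_*)$ is compact, and it suffices to study the eigenvalue equation
\begin{equation}\label{eig}
\lambda g=-\nabla^*(\nabla g+g\,Gf_*+f_*Gg),\qquad\gamma(g)=0 .
\end{equation}

Let $g\in H^1_{\rm loc}$ solve \eqref{eig}, with $\e^{-k\<x\>}g\in\mH$ for large $k$. We claim that $\e^{k\<x\>}g\in\mH^1$ for all $k$. Let $k$ be large and $\zeta=\exp\min\{k\<x\>,n-k\<x\>\}$. Testing with $\zeta^2\bar g$, after inserting a cutoff, gives
\[
\|\nabla(\zeta g)\|^2\leq C\big(\|\zeta g\|^2+\|\zeta f_*\|^2\big),
\]
with $C$ independent of $n$. Since $\log f_*$ is Lipschitz, \eqref{tail} shows that $\|\zeta f_*\|$ and $\|\zeta g\|_{L^1(\gamma)}$ are bounded in $n$. The claim follows from \eqref{ehr} as $n\to\infty$.

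Thus a solution $g=f_*\varphi$ of \eqref{eig} lies in $\mH^1$ if and only if $\varphi\in H^1(\rho_*)$. On the mean-zero subspace of $L^2(\rho_*)$, let $A_*$ be the Dirichlet operator of $\rho_*$, and let $K_*\varphi$ be $K(\varphi\rho_*)$ minus its mean. Both $A_*^{-1}$ and $K_*$ are compact and self-adjoint, with values in $H^1(\rho_*)$. Equation \eqref{eig} becomes
\[
(\lambda A_*^{-1}+I+K_*)\varphi=0 .
\]
The form of $I+K_*$ is $Q$, and the range of $K_*$ consists of Lipschitz functions.

If $\rho_*$ is stable, then $K_*$ has no eigenvalue $\leq-1$. So $I+K_*>0$, and every eigenvalue $\lambda$ is negative.

If $\rho_*$ is unstable, let $\ell(\lambda)$ be the bottom of the spectrum of $\lambda A_*^{-1}+K_*$. It is continuous in $\lambda\geq0$, and $\ell(0)<-1$. For large $\lambda$ we have $\ell(\lambda)>-1$. Otherwise there would be unit vectors $\varphi_n$ with $(A_*^{-1}\varphi_n,\varphi_n)\to0$ and $(K_*\varphi_n,\varphi_n)\leq-1$. The first property forces $\varphi_n\to0$ weakly, which contradicts the second. Hence $\ell(\lambda)=-1$ for some $\lambda>0$, and this $\lambda$ is an eigenvalue in \eqref{eig}.
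\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:basin}}]
(i) By Lemma \ref{lem:spec}, a stable equilibrium attracts a neighborhood of itself in $\sD$. Its basin is open because each $S_t$ is continuous.

(ii) We combine invariant cones with backward uniqueness, as in the study of stable sets in \cite[Chapter 6]{Hen81}. Let $f_*$ be unstable and $L=DS_1(f_*)$. Split $\mH_0=E^u\oplus E^c$ according to the parts of the spectrum outside and inside the closed unit disc. Then $E^u\neq0$. Choose an equivalent norm $|g|=\max\{|g^u|,|g^c|\}$ and numbers $a>b>1$ such that $|Lg^u|\geq a|g^u|$ and $|Lg^c|\leq b|g^c|$. Let
\[
\mathscr C:=\{g\in\mH_0:|g^u|>|g^c|\}.
\]
Fix $\eps<(a-b)/2$ and a closed ball $\mathcal U\subset f_*+\mH_0$ around $f_*$ on which $|DS_1-L|\leq\eps$. Suppose that $f,f'\in\mathcal U$ and $f-f'\in\mathscr C$. Then $S_1f-S_1f'\in\mathscr C$, and its norm is at least $(a-\eps)|f-f'|$. Since $a-\eps>1$, two points whose orbits under $S_1$ stay in $\mathcal U$ cannot differ by an element of $\mathscr C$.

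By separability, the interiors of countably many such balls cover all unstable equilibria. By Lemma \ref{lem:flow}, $\sD_{\rm u}$ is then covered by countably many closed sets of the form
\[
\cA=\{f\in\sD:S_jf\in\mathcal U\text{ for all integers }j\geq n\}.
\]
For a finite rational combination $g$ of the $g_k$, let $\cA_g$ be the Borel set of those $f\in\cA$ with $DS_n(f)g\in\mathscr C$. The cone $\mathscr C$ is open and non-empty, so Lemma \ref{lem:flow} gives $\cA=\bigcup_g\cA_g$. If $f\in\cA_g$, then $S_n(f+sg)-S_nf\in\mathscr C$ for all small $s\neq0$, and therefore $f+sg\notin\cA$. Thus every line parallel to $g$ meets $\cA_g$ in a countable set. By Fubini's theorem in the finitely many coordinates involved in $g$, the point $f_0+\sum_k\xi_kg_k$ lies in $\cA_g$ with probability zero. This proves that $\sD_{\rm u}$ is null.

If some $\cA$ had an interior point in $\sD$, it would have one with $\operatorname{ess\,inf}f_0>0$, obtained by mixing with the constant $1$. With the $g_k$ small enough, $f_0+\sum_k\xi_kg_k$ would always lie in $\cA$, a contradiction. So each $\cA$ is nowhere dense, and $\sD_{\rm u}$ is meagre.

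(iii) In this case $\sD=\sD_{\rm s}\cup\sD_{\rm u}$ by Theorem \ref{thm:od}. The claim follows from (i), (ii) and Baire's theorem.
\end{proof}

\subsection{Dependence on the temperature}

\begin{proof}[{\bf Proof of Theorem \ref{thm:temp}}]
Let $\Gamma_\beta(u)\propto\e^{-\beta(V+u)}$, $\cM_\beta(u)=u-K\Gamma_\beta(u)$ and $\Phi_\beta=\cF_\beta\circ\Gamma_\beta$. As in Lemma \ref{lem:basic}(i), these maps are jointly analytic on $(0,\infty)\times\mX$. The moment bound in Theorem \ref{thm:LS}(iii) is uniform for $\beta\in I$. Hence
\[
\mathcal Z:=\{(\beta,u)\in I\times\mX:\cM_\beta(u)=0\}
\]
is compact, and it is homeomorphic to the set in the statement.

Let $(\beta_0,u_0)\in\mathcal Z$, and take $P$ as in Lemma \ref{lem:simon}. Locally, the equation $\cM_\beta(u)+P(u-u_0)=\xi$ has an analytic solution $u=\Psi(\beta,\xi)$. Near $(\beta_0,u_0)$, the set $\mathcal Z$ is therefore parametrized by
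\[
\{(\beta,\xi)\in I\times\operatorname{ran}P:\ P(\Psi(\beta,\xi)-u_0)=\xi\}.
\]
So $\mathcal Z$ is a finite union of analytic images of compact semianalytic sets in finite-dimensional spaces.

Let $(\beta,u)$ and $(\beta,u')$ be distinct points of $\mathcal Z$. Then $u-u'=K(\Gamma_\beta(u)-\Gamma_\beta(u'))$. Since $\Gamma_\beta$ is Lipschitz on bounded sets and $K$ is compact, all the vectors $(u-u')/\|u-u'\|$ lie in one compact subset of the unit sphere of $\mX$. Choose a bounded linear map $\Lambda:\mX\to\mR^n$ that does not vanish on this subset. Then $(\beta,u)\mapsto(\beta,\Lambda u,\Phi_\beta(u))$ is a homeomorphism from $\mathcal Z$ onto a compact subanalytic set $\mathcal Z'$.

By \eqref{coer} and Lemma \ref{lem:basic}(i), $\cF_\beta$ has a minimizer $\rho$. Apply \eqref{id} at inverse temperature $\beta$ to $\nu=(1-\tau)\rho+\tau\sT\rho$. Convexity of the entropy gives $0\leq-\tau h(\rho)+O(\tau^2)$, so $\rho\in\sE_\beta$. Therefore $\min\cF_\beta$ is the minimum of the last coordinate over the fibre of $\mathcal Z'$ above $\beta$. It is a bounded subanalytic function of $\beta$.

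We finish with two theorems on bounded subanalytic sets \cite[Section 4]{DM96}. First, a subanalytic function of one variable is analytic outside a finite set. Second, by Hardt's theorem, the projection $\mathcal Z'\to I$ is topologically trivial over each component of the complement of a finite set. We take for $J$ the union of these two finite sets.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS08} Ambrosio, L., Gigli, N. and Savar\'e, G.: {\it Gradient Flows in Metric Spaces and in the Space of Probability Measures}. 2nd ed., Birkh\"auser, Basel (2008).

\bibitem{BGL14} Bakry, D., Gentil, I. and Ledoux, M.: {\it Analysis and Geometry of Markov Diffusion Operators}. Springer, Cham (2014).

\bibitem{BGMZ18} Bardet, J.-B., Gozlan, N., Malrieu, F. and Zitt, P.-A.: Functional inequalities for Gaussian convolutions of compactly supported measures: explicit bounds and dimension dependence. {\it Bernoulli} {\bf 24} (2018), 333--353.

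\bibitem{BBD25} Bauerschmidt, R., Bodineau, T. and Dagallier, B.: A criterion on the free energy for log-Sobolev inequalities in mean-field particle systems. arXiv:2503.24372 (2025).

\bibitem{BKRS15} Bogachev, V.I., Krylov, N.V., R\"ockner, M. and Shaposhnikov, S.V.: {\it Fokker--Planck--Kolmogorov Equations}. Amer. Math. Soc., Providence (2015).

\bibitem{BV05} Bolley, F. and Villani, C.: Weighted Csisz\'ar--Kullback--Pinsker inequalities and applications to transportation inequalities. {\it Ann. Fac. Sci. Toulouse Math.} {\bf 14} (2005), 331--352.

\bibitem{CGPS20} Carrillo, J.A., Gvalani, R.S., Pavliotis, G.A. and Schlichting, A.: Long-time behaviour and phase transitions for the McKean--Vlasov equation on the torus. {\it Arch. Ration. Mech. Anal.} {\bf 235} (2020), 635--690.

\bibitem{CGW23} Carrillo, J.A., Gvalani, R.S. and Wu, J.S.-H.: An invariance principle for gradient flows in the space of probability measures. {\it J. Differential Equations} {\bf 345} (2023), 233--284.

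\bibitem{CGM08} Cattiaux, P., Guillin, A. and Malrieu, F.: Probabilistic approach for granular media equations in the non-uniformly convex case. {\it Probab. Theory Related Fields} {\bf 140} (2008), 19--40.

\bibitem{Chi03} Chill, R.: On the \L ojasiewicz--Simon gradient inequality. {\it J. Funct. Anal.} {\bf 201} (2003), 572--601.

\bibitem{Chi22} Chizat, L.: Mean-field Langevin dynamics: exponential convergence and annealing. {\it Trans. Mach. Learn. Res.} (2022).

\bibitem{CJS25} Choi, B., Jeong, S. and Seo, G.: Wasserstein--\L ojasiewicz inequalities and asymptotics of McKean--Vlasov equation. Preprint (2025).

\bibitem{Cor25} Cormier, Q.: On the stability of the invariant probability measures of McKean--Vlasov equations. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 61} (2025), 2405--2429.

\bibitem{Daw83} Dawson, D.A.: Critical dynamics and fluctuations for a mean-field model of cooperative behavior. {\it J. Stat. Phys.} {\bf 31} (1983), 29--85.

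\bibitem{DM96} van den Dries, L. and Miller, C.: Geometric categories and o-minimal structures. {\it Duke Math. J.} {\bf 84} (1996), 497--540.

\bibitem{DT18} Duong, M.H. and Tugaut, J.: The Vlasov--Fokker--Planck equation in non-convex landscapes: convergence to equilibrium. {\it Electron. Commun. Probab.} {\bf 23} (2018), No. 19.

\bibitem{FIP04} Feireisl, E., Issard-Roch, F. and Petzeltov\'a, H.: A non-smooth version of the \L ojasiewicz--Simon theorem with applications to non-local phase-field systems. {\it J. Differential Equations} {\bf 199} (2004), 1--21.

\bibitem{FLP07} Feireisl, E., Lauren\c cot, P. and Petzeltov\'a, H.: On convergence to equilibria for the Keller--Segel chemotaxis model. {\it J. Differential Equations} {\bf 236} (2007), 551--569.

\bibitem{Fol86} F\"ollmer, H.: Time reversal on Wiener space. In: Lecture Notes in Mathematics, vol. {\bf 1158}, Springer, Berlin (1986), 119--129.

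\bibitem{GIMV19} Golse, F., Imbert, C., Mouhot, C. and Vasseur, A.F.: Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation. {\it Ann. Sc. Norm. Super. Pisa Cl. Sci.} {\bf 19} (2019), 253--295.

\bibitem{GM22} Guerand, J. and Mouhot, C.: Quantitative De Giorgi methods in kinetic theory. {\it J. \'Ec. polytech. Math.} {\bf 9} (2022), 1159--1181.

\bibitem{HMS11} Hairer, M., Mattingly, J.C. and Scheutzow, M.: Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. {\it Probab. Theory Related Fields} {\bf 149} (2011), 223--259.

\bibitem{Hen81} Henry, D.: {\it Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Mathematics, vol. {\bf 840}, Springer, Berlin (1981).

\bibitem{HWX26} Hua, S., Wang, T. and Xie, L.: Long-time behavior of McKean--Vlasov stochastic systems with singular coefficients. arXiv:2609.27267 (2026).

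\bibitem{Leo12} L\'eonard, C.: Girsanov theory under a finite entropy condition. In: {\it S\'eminaire de Probabilit\'es XLIV}, Springer, Berlin (2012), 429--465.

\bibitem{Loj63} \L ojasiewicz, S.: Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels. In: {\it Les \'Equations aux D\'eriv\'ees Partielles}, CNRS, Paris (1963), 87--89.

\bibitem{Mon26} Monmarch\'e, P.: Equivalence between $N$-particle log-Sobolev inequalities and non-linear \L ojasiewicz inequalities for a class of mean field systems. arXiv:2609.06574 (2026).

\bibitem{MR25} Monmarch\'e, P. and Reygner, J.: Local convergence rates for Wasserstein gradient flows and McKean--Vlasov equations with multiple stationary solutions. {\it Probab. Theory Related Fields} (2025).

\bibitem{NWS22} Nitanda, A., Wu, D. and Suzuki, T.: Convex analysis of the mean field Langevin dynamics. In: {\it Proceedings of AISTATS} (2022).

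\bibitem{Sch85} Scheutzow, M.: Noise can create periodic behavior and stabilize nonlinear diffusions. {\it Stoch. Proc. Appl.} {\bf 20} (1985), 323--331.

\bibitem{Sim83} Simon, L.: Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. {\it Ann. of Math.} {\bf 118} (1983), 525--571.

\bibitem{Tem97} Temam, R.: {\it Infinite-Dimensional Dynamical Systems in Mechanics and Physics}. 2nd ed., Springer, New York (1997).

\bibitem{Tre16} Trevisan, D.: Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. {\it Electron. J. Probab.} {\bf 21} (2016), No. 22.

\bibitem{Tug13a} Tugaut, J.: Convergence to the equilibria for self-stabilizing processes in double-well landscape. {\it Ann. Probab.} {\bf 41} (2013), 1427--1460.

\bibitem{Tug13b} Tugaut, J.: Self-stabilizing processes in multi-wells landscape in $\mR^d$ -- convergence. {\it Stoch. Proc. Appl.} {\bf 123} (2013), 1780--1801.

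\bibitem{Vil09} Villani, C.: Hypocoercivity. {\it Mem. Amer. Math. Soc.} {\bf 202} (2009), No. 950.

\bibitem{Wan17} Wang, F.-Y.: Hypercontractivity and applications for stochastic Hamiltonian systems. {\it J. Funct. Anal.} {\bf 272} (2017), 5360--5383.

\end{thebibliography}
\end{document}
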